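\documentclass[11pt]{article}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\X}{\mathcal{X}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\heading}[1]{\bigskip\centerline{\bf #1}\bigskip}
\def\ZZ{\mathbb{Z}}
\def\FF{\mathbb{F}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\ov{\overline}
\def\wt{\widetilde}
\def\age{\operatorname{age}}

\begin{document}

\title{\Large SMITH THEORY FOR PROJECTIVE SPACE MODULO\\ A SOLVABLE GROUP OF SYMPLECTOMORPHISMS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let a finite solvable group act symplectically on $\CC\PP^n$. We prove that every component of the fixed locus is homotopy equivalent to a complex projective space, and has the degree and first Chern class of a linear subspace. It follows that every nilpotent action has a linear model with the same fixed loci (up to homotopy) and the same ages, and that every finite supersolvable group of symplectomorphisms of $\CC\PP^n$ embeds in $PU(n+1)$. For smooth actions, constraints of this kind on fixed loci are limited to $p$-groups and to cohomology mod $p$. We read off the rational cohomology of the fixed locus from the orbifold quantum cohomology of the quotient, find lines in the fixed locus by localization mod $p$, and use Gopakumar--Vafa integrality to pass from one prime to the next.
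\end{abstract}

\section{Introduction} \label{section:intro}

Fix a finite group $\Gamma$ of symplectomorphisms of $\PP^n=\CC\PP^n$, with the Fubini--Study form scaled so that a line has area $1$. If $\Gamma \subset PU(n+1)$, its fixed locus is a disjoint union of linear subspaces, one for each common eigenspace. A general $\Gamma$ comes only with an invariant almost complex structure. Smith theory (\cite{Br}, Chapter VII) recovers part of the linear picture: when $\Gamma$ is a $p$-group, each fixed component has the mod $p$ cohomology of a projective space. This cannot be iterated with two different primes, since it says nothing, for example, about the mod $3$ cohomology of the fixed locus of an involution. For smooth actions the failure is real. Already $\ZZ_6$ acts smoothly on projective spaces with fixed components that are not cohomology projective spaces (see \cite{Ol}, \cite{KP}).

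Our goal is to show that for symplectic actions the linear picture holds integrally, and for all solvable groups. The starting point is W.~D.~Gillam's verification \cite{Gi} of the Crepant Resolution Conjecture for the manifold of flags in $\CC^3$ modulo an involution. He first finds the fixed locus and then computes the orbifold quantum cohomology. In his multiplication table, the untwisted sector is generated by a divisor $S_1$ with $(S_1^2-8q)(S_1^2+q)=0$, and the twisted sector is a free module of rank one over the factor $S_1^2=8q$. We will see that associativity forces this kind of behavior. The computation can therefore be run backwards, using the quantum product to determine a fixed locus about which nothing is known in advance.

To argue by induction we need a class of manifolds that contains the fixed components of its members. Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$ such that
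\begin{equation} \label{index}
[\omega] \text{ is integral and } c_1(M)=(n+1)[\omega] \text{ in } H^2(M,\RR).
\end{equation}
The \emph{degree} of a curve is its area, and a \emph{line} is a pseudoholomorphic sphere of degree $1$. Let $N(M) \in \ZZ$ be the Gromov--Witten count of lines through two points. Call $M$ a \emph{quantum projective space} if it is a point, or if it satisfies (\ref{index}) and $N(M)=\pm1$. The basic example is $\PP^n$, and every example is homotopy equivalent to $\PP^n$ (Lemma~\ref{lem:recognition}).

Let $L$ be a Hermitian line bundle on $M$ with a connection of curvature $-2\pi i\omega$, and put $h=c_1(L)$. On a quantum projective space every symplectomorphism lifts to an automorphism of $L$ with its metric and connection, uniquely up to a scalar. A symplectic action of $\Gamma$ thus gives a central extension
$$1 \to U(1) \to \wt\Gamma \to \Gamma \to 1$$
acting on $L$. Over a component $F$ of $M^\Gamma$, the group $\wt\Gamma$ acts on $L$ by a character $\lambda_F$ of \emph{weight one}, meaning that it is the identity on $U(1)$. We write $\chi$ for the Euler characteristic.

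\begin{thm} \label{thm:main}
Let a finite solvable group $\Gamma$ act symplectically on $M=\PP^n$, or on any quantum projective space $M$ of dimension $2n$.
\begin{enumerate}
\item[(a)] Every component $F$ of $M^\Gamma$ is a quantum projective space. In particular, if $\dim F=2k$, then $F$ is homotopy equivalent to $\PP^k$, $\int_F \omega^k=1$, and $c_1(F)=(k+1)h$.
\item[(b)] Distinct components have distinct characters $\lambda_F$.
\item[(c)] We have $\chi(M^\Gamma) \leq n+1$, with equality if $\wt\Gamma$ is abelian.
\end{enumerate}
\end{thm}

For a subgroup $H$ and a weight one character $\lambda$ of $\wt H$, let $M^H_\lambda$ be the part of $M^H$ with character $\lambda$. For $g \in \wt\Gamma$ put
$$\theta_M(g) := \sum_{F} \chi(F)\,\lambda_F(g),$$
the sum running over the components of $M^g$. If $M=\PP V$ is the space of one-dimensional quotients of a representation $V$, then $\theta_M$ is the character of $V$.

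\begin{thm} \label{thm:linear}
Let a finite group $\Gamma$ act faithfully and symplectically on a quantum projective space $M$ of dimension $2n$.
\begin{enumerate}
\item[(a)] If $\Gamma$ is nilpotent, then $\theta_M$ is the character of an $(n+1)$-dimensional representation $V$ of $\wt\Gamma$. For all $H$ and $\lambda$, the spaces $M^H_\lambda$ and $(\PP V)^H_\lambda$ are both empty or are homotopy equivalent. Each element of $\Gamma$ has the same age along corresponding fixed components.
\item[(b)] For any $\Gamma$, the function $\theta_M$ is a virtual character of $\wt\Gamma$.
\item[(c)] If $\Gamma$ is supersolvable, it is isomorphic to a subgroup of $PU(n+1)$.
\end{enumerate}
\end{thm}

In the situation of (a), $[M/\Gamma]$ and $[\PP V/\Gamma]$ therefore have the same Chen--Ruan cohomology as graded vector spaces. We do not claim that the two actions are conjugate, or that their tangent representations agree. We have not been able to remove the solvability hypothesis from Theorem~\ref{thm:main} or the supersolvability hypothesis from Theorem~\ref{thm:linear}(c).

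For $n=2$, W.~Chen used four-dimensional methods to show that cyclic groups, among others, are conjugate to linear ones (see \cite{Ch}). In all dimensions, I.~Mundet i Riera \cite{Mu} proved that finite groups of Hamiltonian diffeomorphisms have abelian subgroups of bounded index. M.~Atallah and E.~Shelukhin \cite{AS} used Floer theory to compare the total Betti number of a manifold with that of the fixed locus of a periodic Hamiltonian diffeomorphism (see also \cite{BSWX}). Z.~Zhou \cite{Zh} recently showed how to recognize the homotopy type of $\PP^n$ from a count of lines through two points, and this is what makes quantum projective spaces a suitable class for our induction.

In Section~\ref{section:orbcoho} we study $\X=[M/\langle g \rangle]$ for a single periodic $g$, and determine the rational cohomology and the age of each fixed component $F$. In Section~\ref{section:lines} we take $g$ of prime order $p$ and show that $F$ satisfies (\ref{index}), with $N(F)$ prime to $p$. To continue with another prime we need $N(F)=\pm1$. We prove this in Section~\ref{section:gwy}, by applying a version of the integrality theorem of E.~Ionel and T.~Parker \cite{IP} to a Calabi--Yau vector bundle $Y$. The theorems are deduced in Section~\ref{section:groups}. Throughout we use symplectic Gromov--Witten theory with its usual properties, for which see \cite{MS}, \cite{FO}, \cite{Pa}, and, for orbifolds, \cite{CR} and \cite{MSS}.

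\section{Orbifold Quantum Cohomology of $\X$} \label{section:orbcoho}

We begin with the untwisted sector. Results like the following are due to Zhou \cite{Zh}. Under the hypothesis (\ref{index}) the proof is short, so we include it.

\begin{lem} \label{lem:recognition}
Suppose that $M$ satisfies (\ref{index}), $n \geq 1$, and $N=N(M) \neq 0$. Put $\delta=\int_M h^n$. Then $H^*(M,\QQ)=\QQ[h]/\langle h^{n+1}\rangle$ and
$$QH^*(M)=\QQ[h,q]/\langle h^{n+1}-\delta N q\rangle.$$
If $N=\pm1$, then $\delta=1$ and $M$ is homotopy equivalent to $\PP^n$.
\end{lem}

\begin{proof}
Since $M$ is monotone, its quantum product is defined over any field $K$. Take one in which $N \neq 0$ and set $q=1$. The resulting ring is graded mod $2n+2$, with pieces $H^0,\dots,H^{2n+1}$. The Divisor Axiom gives $h \star \pt = N$, so $h\star$ is an isomorphism of degree $2$. As $H^{2n+1}=0$, all odd cohomology vanishes. On $H^i$ with $i<2n$ the operator $h \star$ is the cup product, so $H^*(M,K)=K[h]/\langle h^{n+1}\rangle$. Taking $K=\QQ$ gives the first two claims.

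If $N=\pm 1$, every field is allowed, so $H^*(M,\ZZ)=\ZZ[h]/\langle h^{n+1}\rangle$ and $\delta=1$. For generic $J$, the lines with a marked point mapping to a given $x \in M$ form a closed oriented manifold. The universal curve over it is an $S^2$-bundle which maps to $M$ with degree $N$, and a section of the bundle is collapsed to $x$. This map lifts to the universal cover of $M$, so $M$ is simply connected. The map $M \to \PP^n$ classifying $h$ is then a homotopy equivalence.
\end{proof}

\heading{The twisted sector}

For the moment let $M$ be any closed symplectic manifold with $[\omega]$ integral and $c_1(M)=r[\omega]$, $r>0$. Let $g$ be a symplectomorphism of order $m$, and put $G=\langle g\rangle$, $\X=[M/G]$. A stable map to $\X$ is an equivariant map $u$ to $M$ from an admissible $G$-cover, and its degree is $\frac1m\int u^*\omega$. The small orbifold quantum cohomology is a ring structure on $R \otimes \CC[q^{\pm 1/m}]$, where
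$$R=\bigoplus_{\gamma \in G} R_\gamma, \qquad R_\gamma=H^*(M^\gamma,\CC)^G.$$
Notice that $R_g$ and $R_{g^{-1}}$ are each the whole cohomology of $M^g$. We use the following properties (\cite{CR}, Theorems 3.4.2 and 3.4.3; see also \cite{MSS}, Section 2).
\begin{enumerate}
\item The product is associative, is supercommutative for the usual parity of cohomology classes, and takes $R_\gamma \times R_{\gamma'}$ into the sector of $\gamma\gamma'$. It is compatible with the Poincar\'e pairing, which is perfect on $R_\gamma \times R_{\gamma^{-1}}$.
\item The untwisted sector is the ring $QH^*(M)^G$. (A $G$-cover of a genus zero curve with no twisted markings is trivial.)
\item The product is graded, where $q$ has degree $r$, and $H^i(F)$ has degree $i/2+\age(F)$ for a component $F$ of $M^g$.
\item The operator $h\star$ involves only nonnegative powers of $q$, and its constant term is the cup product with the restriction of $h=[\omega]$.
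\end{enumerate}

The algebra in the next lemma is familiar from equivariant topological field theory (see \cite{MoS}).

\begin{lem} \label{lem:even}
If $QH^*(M)^G$ is semisimple at $q=1$, then $M^g$ has no odd rational cohomology. Its total Betti number is therefore the Lefschetz number of $g$.
\end{lem}

\begin{proof}
Set $q=1$ and let $e$ be a primitive idempotent of $R_1$, so that $eR_1=\CC e$. Suppose $a \in eR_g$ is odd and nonzero. There is a class $b \in eR_{g^{-1}}$ which pairs nontrivially with $a$. Then $a\star b$ is a nonzero element of $\CC e$, and we may assume $a\star b=e$. Since $a \star a=0$, we get $a=a\star a\star b=0$, a contradiction. The last claim holds because $\chi(M^g)$ is the Lefschetz number.
\end{proof}

For example, any symplectic involution of the monotone manifold of flags in $\CC^3$ that acts on cohomology like the one in \cite{Gi} has a fixed locus of total Betti number $2$.

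From now on in this section, $M$ is a quantum projective space with $n \geq 1$. Lift $g$ to an automorphism of $L$ of order $m$, and let $e^{2\pi i a_F}$ be its eigenvalue over the component $F$ of $M^g$. We write $\{a\}$ for the fractional part of $a$.

\begin{prop} \label{prop:cyclic}
The numbers $a_F$ are distinct mod $\ZZ$. A component $F$ of dimension $2k$ has $H^*(F,\QQ)=\QQ[h]/\langle h^{k+1}\rangle$, and
\begin{equation} \label{age}
\age(F)=\sum_{F'} \chi(F')\,\{a_F-a_{F'}\}.
\end{equation}
\end{prop}

\begin{proof}
By Lemmas~\ref{lem:recognition} and \ref{lem:even}, $R_g$ has dimension $n+1$. The lift of $g$ makes $L$ a line bundle on $\X$. The degree of a line bundle on a twisted curve is congruent mod $\ZZ$ to the sum of its ages at the markings. Hence the coefficient of $q^d$ in $h\star$ can map $H^*(F)$ nontrivially to $H^*(F')$ only if $d \equiv a_F-a_{F'}$. It follows that the operator $A=h\star$ preserves the graded space
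$$E := \bigoplus_F \ \bigoplus_{b \in -a_F+\ZZ} H^*(F,\CC)\, q^b .$$
This space is free of rank $n+1$ over $\CC[q^{\pm1}]$. The operator $A$ has degree $1$, and $A^{n+1}=\pm q$ by associativity. A graded module over $\CC[A^{\pm1}]$ is free, so $E$ is free of rank one over $\CC[A^{\pm1}]$. Its graded pieces $E_t$ are thus one-dimensional and indexed by a coset of $\ZZ$, and each $A:E_t \to E_{t+1}$ is an isomorphism.

Being one-dimensional, $E_t$ lies in a single summand $H^*(F_t)q^{b_t}$. By property 4 we have $b_{t+1} \geq b_t$. If equality holds, then $F_{t+1}=F_t$ and $A$ acts on $E_t$ as the cup product with $h$. So for a fixed $b$, the $t$ with $b_t=b$ are consecutive, and the space
$$\bigoplus_{a_F \equiv -b} H^*(F,\CC)$$
is zero or has a basis $v,hv,\dots,h^kv$, with $v$ homogeneous and supported on one component. This proves everything except (\ref{age}).

Let $b<b'$ be consecutive values of $b_t$, belonging to components $F$ and $F'$. Then $A$ takes the top class of $F$ to the unit class of $F'$, up to scalars and powers of $q$. Comparing degrees gives
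\begin{equation} \label{step}
\age(F')+(n+1)b' = \age(F)+(n+1)b+\chi(F).
\end{equation}
This determines the ages up to a common constant.

To find the constant, set $q=1$. By Lemma~\ref{lem:even}, applied to the powers of $g$, all of $R$ is even. We have just seen that $R_g \cong R_1$ as an $R_1$-module. So for each primitive idempotent $e \in R_1$ there is a nonzero $a \in eR_g$, and $a$ is invertible in $eR$ as in the proof of Lemma~\ref{lem:even}. Thus $eR=\CC[a]/\langle a^m-c\rangle$ with $c \neq 0$, and $R$ is semisimple. Let $\mu$ be the operator on $R$ which multiplies a homogeneous class by its degree minus $n/2$. At a semisimple point of a Frobenius manifold, $\mu$ is the commutator of the matrix of rotation coefficients with multiplication by the Euler field (\cite{Du}, Lecture 3; the eigenvalues of the latter need not be distinct). At our point the Euler field is $(n+1)h$, and multiplication by it preserves each sector. Hence $\mu$ has trace zero on $R_g$:
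\begin{equation} \label{trace}
\sum_F \chi(F)\left(\age(F)+\frac{\chi(F)-1-n}{2}\right)=0 .
\end{equation}
The right side of (\ref{age}) satisfies (\ref{step}), and it satisfies (\ref{trace}) because $\{a\}+\{-a\}=1$ for $a \notin \ZZ$. These equations have only one solution.
\end{proof}

\section{Lines in the Fixed Locus} \label{section:lines}

The twisted sector does not tell us the first Chern class of $F$, or whether $F$ contains any lines. For this we let $g$ act on the lines of $M$.

\begin{prop} \label{prop:lines}
Let $g$ be a symplectomorphism of prime order $p$ of a quantum projective space $M$, and let $F$ be a component of $M^g$ of dimension $2k>0$. Then $c_1(F)=(k+1)[\omega]$ in $H^2(F,\RR)$, and $N(F)$ is prime to $p$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:cyclic}, $c_1(F)=r[\omega]$ for some $r$. Fix distinct points $x,y \in F$. Lines are simple curves, so there is a compatible almost complex structure on $F$ for which the space $X$ of lines in $F$ with two markings at $x$ and $y$ is regular. There is no bubbling in degree $1$, so $X$ is empty or is a closed oriented manifold of dimension $2(r-k-1)$. Extend the almost complex structure to a $g$-invariant compatible $J$ on $M$.

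Consider the Hilbert manifold of degree one maps $u:\PP^1 \to M$, of a fixed high Sobolev class, with $u(0)=x$ and $u(\infty)=y$. To remove the reparameterization group $\CC^*$ we impose two conditions: the unit disk has area $1/2$, and parallel transport in $L$ along $u([0,\infty])$ is a given isometry $L_x \to L_y$. These conditions are $g$-invariant, because a lift of $g$ acts on $L_x$ and $L_y$ by the same scalar. They cut the $\CC^*$-orbit of a line transversally in one point. Indeed, the area of the disk grows from $0$ to $1$ with its radius, and when the ray turns once it sweeps out area $1$, so the parallel transport turns once, monotonically.

The Cauchy--Riemann equation and these two conditions define a $\ZZ_p$-equivariant Fredholm section of index $0$. Its zero set is compact and its Euler number is $N(M)$. Its restriction to the fixed maps cuts out $X$ transversally. Along $X$, the moving part of the linearization is a real Cauchy--Riemann operator on the sections of $u^*N_{F/M}$ vanishing at $0$ and $\infty$. It is equivariantly homotopic to its complex linear part, which preserves the decomposition $N_{F/M}=\bigoplus_{w=1}^{p-1} N_w$ into eigenbundles of $g$. Let $I_w \in K(X)$ be the index bundle of the summand $N_w$. Its rank $\rho_w$ is the same on all of $X$, since $c_1(N_w)$ is rationally a multiple of $h$.

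By equivariant finite-dimensional reduction \cite{CMS}, $N(M)$ is the integral of a compactly supported equivariant Euler class over a $\ZZ_p$-manifold. The localization theorem in $\ZZ_p$-equivariant cohomology with coefficients in $\FF_p$ gives
\begin{equation} \label{localization}
N(M) = \int_X \ \prod_{w=1}^{p-1}\Big( \sum_{i \geq 0} c_i(I_w)\,(wt)^{\rho_w-i} \Big)^{-1} \quad \text{in } \FF_p[t^{\pm1}],
\end{equation}
where $t$ generates $H^2(B\ZZ_p,\FF_p)$.

The evaluation map $X \times \PP^1 \to F$ is constant on $X \times \{0\}$, so it pulls $h$ back to the generator of $H^2(\PP^1)$. By Proposition~\ref{prop:cyclic}, ${\rm ch}(N_w)$ is a polynomial in $h$, so its pullback also comes from $\PP^1$. The index theorem for families now shows that ${\rm ch}(I_w)=\rho_w$. Thus the Chern classes of $I_w$ of positive degree are torsion, and every monomial in them of positive degree has integral $0 \in \ZZ$.

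If $X$ were empty or of positive dimension, the right side of (\ref{localization}) would therefore vanish, whereas $N(M)=\pm1$. So $r=k+1$, and (\ref{localization}) reads $N(M) \equiv N(F)\prod_w w^{-\rho_w}$ mod $p$.
\end{proof}

\section{Gromov--Witten Theory of $Y$} \label{section:gwy}

The purpose of this section is to prove the following statement, which will be applied to the fixed components. No group action is involved.

\begin{prop} \label{prop:unit}
If $M$ satisfies (\ref{index}), $n \geq 1$, and $N(M) \neq 0$, then $N(M)=\pm1$.
\end{prop}

If $n=1$ then $M$ is a sphere of area $1$, so we assume $n \geq 2$. Put $c=\delta N(M)$, a nonzero integer. By Lemma~\ref{lem:recognition}, the quantum cohomology of $M$ is that of $\PP^n$ with $q$ replaced by $cq$. The WDVV equations allow any value of $c$. We will show that the integrality of multiple cover contributions does not. (For the arithmetic of congruences of the kind we use, see \cite{KSV}.)

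\heading{The local invariants}

Let $Y$ be the total space of $L^{-1} \oplus L^{-n}$ over $M$, with its usual symplectic form, and let $Z \subset Y$ be a fiber. Then $c_1(Y)=0$ in real cohomology, $\dim Y=2n+4 \geq 8$, and $\dim Z=4$. A compatible almost complex structure on $M$ and the connection on $L$ give one on $Y$. Since both line bundles are negative, every nonconstant stable map lies in the zero section. The virtual number of genus zero, degree $d$ stable maps to $Y$ with one marking on $Z$ is thus defined, and equals (see \cite{Zi})
$$K_d(M) = \int_{[\ov M_{0,1}(M,d)]^{\rm vir}} ev^*(\pt)\; e\big(H^1(\Sigma,u^*(L^{-1}\oplus L^{-n}))\big).$$
Here $H^1$ denotes the obstruction bundle with that fiber over $u:\Sigma \to M$.

\begin{lem} \label{lem:scaling}
We have $K_d(M)=c^dK_d(\PP^n)$ and $K_1(\PP^n)=\pm(n-1)!$.
\end{lem}

\begin{proof}
Every genus zero descendant invariant of $M$ of degree $d$, with powers of $h$ as insertions, is $\delta c^d$ times the same invariant of $\PP^n$. This is clear for $d=0$ and for $\langle h^n,h^n\rangle^1=\delta^2N(M)$. All the others are determined from these by WDVV \cite{KM}, topological recursion, and the string and divisor equations. These equations respect the rescaling, because the basis dual to $\{h^i\}$ is $\{h^{n-i}/\delta\}$.

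The Grothendieck--Riemann--Roch formula for the universal curve expresses the Chern classes of the obstruction bundle through $h$, descendant classes, and boundary strata, with universal coefficients (\cite{FP}, \cite{CG}; see \cite{Co} for almost K\"ahler targets). By the Splitting Axiom, $\delta K_d(M)$ is a universal sum over trees, with a descendant invariant at each vertex and the diagonal class at each edge. A tree has one more vertex than it has edges, so each term is $\delta c^d$ times the corresponding term for $\PP^n$.

Finally, the lines through a point of $\PP^n$ form a $\PP^{n-1}$, on which the tautological rank two bundle $S$ is an extension of $\OO(-1)$ by $\OO$. The obstruction bundle is ${\rm Sym}^{n-2}S \otimes \det S$. It has the Chern classes of $\OO(-1)\oplus\dots\oplus\OO(1-n)$, so its Euler number is $\pm(n-1)!$.
\end{proof}

\heading{Multiple covers}

\begin{lem} \label{lem:integrality}
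If $\ell$ is prime and $d=\ell^r$ with $r \geq 1$, then $K_d(M)-\ell^{-2}K_{d/\ell}(M)$ is an integer.
\end{lem}

For closed semipositive manifolds this kind of integrality is Theorem~9.2 of \cite{IP}. Our $Y$ is not closed, and its natural compactification is not semipositive in general, so we give a proof. It follows the cluster argument of Ionel and Parker, with auxiliary parameters in place of their analysis of wall crossing.

\begin{proof}
We prove a more general statement by induction. Let $P$ be an oriented manifold of dimension $s$. Suppose that on an open subset of $Y$ we are given a smooth family of tame almost complex structures $J_v$ and of properly embedded oriented $4$-manifolds $Z_v$, for $v \in P$. For $j \mid d$, let $S_j$ be the set of pairs $(v,T)$, where $T=\frac1j u_*[\Sigma]$ is the normalized current of a genus zero $J_v$-holomorphic stable map of degree $j$ meeting $Z_v$. Taking multiple covers gives $S_j \subset S_d$. With the topology of weak convergence of currents and Hausdorff convergence of supports, Gromov compactness shows that $S_d$ is locally compact, that $S_j$ is closed in it, and that the corresponding space of stable maps is proper over $S_j$. The \emph{level} of a point of $S_d$ is the least $j$ for which it lies in $S_j$.

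A \emph{problem} consists of such a family together with a continuous map $\kappa$ from an open subset of $S_d$ to $\RR^s$ whose zero set is compact. The space of degree $j$ stable maps with one marking on $Z_v$, for varying $v$, has virtual dimension $s$. Pairing its virtual class with the pullback by $\kappa$ of the generator of $H^s(\RR^s,\RR^s\setminus 0)$ gives a number $n_j(\kappa) \in \QQ$. By the usual properties of virtual classes, this number is local near the zero set, is additive over decompositions of the zero set into disjoint closed pieces, and is constant in deformations with compact total zero set. Also, if some components of $\kappa$ are coordinates on $P$, we may drop them and restrict the family to the slice where they vanish. We claim that
$$\beta(\kappa) := n_d(\kappa)-\ell^{-2}n_{d/\ell}(\kappa) \in \ZZ$$
for every problem. The lemma is a case with $s=0$. The claim is trivial if $\kappa$ has no zeros, and we use descending induction on the least level $j$ of a zero.

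\medskip
\noindent\emph{Step 1: reduction to one embedded sphere.}
By the Stone--Weierstrass theorem we may replace $\kappa$, near its zero set, by a smooth function of $v$ and of finitely many periods $T(\alpha_i)$, where the $\alpha_i$ are $2$-forms. It then makes sense for nearby families as well. Perturb the family $J_v$ generically, and subtract a small generic constant from $\kappa$. By compactness this creates no zeros of level less than $j$.

A point of $S_d$ is given by a simple stable map with multiplicities on its components. The spaces of simple stable maps meeting $Z_v$ are now manifolds (\cite{MS}, Chapters 3 and 6), and for each choice of multiplicities $\kappa$ is a smooth function on them with $0$ as a regular value. They have dimension $s$ in the irreducible case and smaller dimension otherwise. Since $\dim Y \geq 8$, each of the following conditions on a simple sphere also has positive codimension: failing to be embedded, meeting $Z_v$ twice, and sharing a tangent line with $Z_v$. So every zero of $\kappa$ is given by an embedded sphere which meets $Z_v$ once, without tangency, and is a nondegenerate solution.

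In particular the zero set is countable, and it has finitely many points of level $j$. A countable compact metric space is totally disconnected. By additivity and induction we may therefore discard everything outside an arbitrarily small open and closed neighborhood of one zero of level $j$. Let this zero be given by the parameter $v_0$ and the sphere $C$. From now on we work in a small tubular neighborhood of $C$, and in a chart of $P$ centered at $v_0=0$.

\medskip
\noindent\emph{Step 2: deformation to a standard sphere.}
The normal bundle of $C$ has degree $-2$. Identify a neighborhood of $C$ with a neighborhood of the zero section in
$$\OO(-1)^{\oplus 2} \oplus \OO^{\oplus (n-1)} \to \PP^1$$
by a diffeomorphism whose derivative along $C$ is complex linear. This gives an integrable structure $J'$ which agrees with $J_0$ along $C$, and so is tame nearby. Let $Z'$ be the fiber of $\OO(-1)^{\oplus 2}$ over the point $C \cap Z_0$. Join $J_0$ to $J'$ through tame structures which agree along $C$. Since $\dim Y>\dim C+\dim Z_0$, there is also an isotopy fixing $C$ which takes the oriented germ of $Z_0$ to that of $Z'$. Extend these to families $(J_{v,t},Z_{v,t})$, $t \in [0,1]$, starting at the given family.

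We may enlarge $P$ by finitely many directions in which the almost complex structure varies, adding the new coordinates to $\kappa$; this does not change $\beta(\kappa)$. Because $C$ is embedded and $[0,1]$ is compact, we can do this so that for every $t$ the linearization at $(0,C)$ of the Cauchy--Riemann equation with its incidence condition is surjective, when $v$ is allowed to vary. The degree $j$ solutions near $(0,C)$ then form a smooth family of manifolds $B_t$ of dimension $s=\dim P$.

A nonzero normal vector field along $C$ changes some period to first order. So $v$ and finitely many periods immerse all the $B_t$ near $(0,C)$. Choose a smooth family of isomorphisms $T_{(0,C)}B_t \to \RR^s$ starting at $d\kappa$. At $t=1$ the sphere $C$ is a nondegenerate solution for $(J',Z')$, so $v$ is a coordinate on $B_1$, and the last isomorphism is $Q\circ dv$ for an invertible matrix $Q$. We can therefore choose smooth functions $\kappa_t$ of $v$ and the periods, vanishing at $(0,C)$ and having these derivatives along $B_t$, such that $\kappa_0=\kappa$ and $\kappa_1=Qv$.

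At $t=1$ we are counting $J'$-holomorphic curves meeting $Z'$, up to the sign of $\det Q$. Any connected compact curve is a translate of $C$ in the trivial directions, and only $C$ meets $Z'$. By the Aspinwall--Morrison formula (\cite{CK}, Theorem 9.2.3) and the Divisor Axiom, its $k$-fold covers contribute $k\cdot k^{-3}$. Hence $\beta(\kappa_1)=\pm1$ if $j=d$, and otherwise
$$\pm\beta(\kappa_1)=(d/j)^{-2}-\ell^{-2}\big(d/(\ell j)\big)^{-2}=0.$$

\medskip
\noindent\emph{Step 3: comparison of the two ends.}
Let $\rho$ be the distance from $(0,\frac1j[C])$, in a metric on pairs $(v,T)$ inducing the weak topology. Take $\epsilon>0$ so small that the solutions with $\rho \leq \epsilon$, for all $t$, form a compact set. The second homology of the tubular neighborhood is generated by $[C]$, so a solution there of level at most $j$ is a curve in the class $[C]$. By Gromov compactness, for small $\epsilon$ such a curve lies in $B_t$, and is close enough to $(0,C)$ that it is a zero of $\kappa_t$ only if it equals $(0,C)$. Since $\kappa_0$ has countably many zeros and $\kappa_1$ has only one, we may also assume that neither has a zero with $\rho=\epsilon$.

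The equation $\kappa_t=0$ cuts out a virtual $1$-cycle in each of the degrees $d$ and $d/\ell$. Map it to the plane by $(t,\rho)$. Its intersection number with the boundary of the rectangle $[0,1]\times[-1,\epsilon]$ is zero, which gives
$$\beta(\kappa_0|_{\rho<\epsilon})-\beta(\kappa_1) = \pm\,\beta\big((\kappa_t,\rho-\epsilon)\big).$$
The right side comes from a problem with parameter space $P\times(0,1)$, all of whose zeros have level greater than $j$. It is an integer by induction. The contribution of the zeros of $\kappa_0$ with $\rho>\epsilon$ is an integer for the same reason. Hence $\beta(\kappa) \in \ZZ$.
\end{proof}

\heading{The number of lines}

\begin{proof}[Proof of Proposition~\ref{prop:unit}]
Choose a prime $\ell>n$ not dividing $c$; it is odd, as $n \geq 2$. Put $G_r=\ell^{2r}K_{\ell^r}(\PP^n)$, so that $G_0=\pm(n-1)!$. Lemma~\ref{lem:integrality} for $\PP^n$ shows that the $G_r$ are integers and that
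$$G_r \equiv G_{r-1} \pmod{\ell^{2r}}.$$
In particular they are prime to $\ell$. Lemma~\ref{lem:integrality} for $M$, together with Lemma~\ref{lem:scaling}, gives
$$c^{\ell^r}G_r \equiv c^{\ell^{r-1}}G_{r-1} \pmod{\ell^{2r}}.$$
Therefore $(c^{\ell-1})^{\ell^{r-1}} \equiv 1$ mod $\ell^{2r}$ for all $r \geq 1$. Suppose $c^{\ell-1} \neq 1$, and let $\ell^a$ be the exact power of $\ell$ dividing $c^{\ell-1}-1$, so that $a \geq 1$. Then the exact power dividing $(c^{\ell-1})^{\ell^{r-1}}-1$ is $\ell^{a+r-1}$, which is impossible for $r \geq a$. So $c=\delta N(M)=\pm1$, and both factors are integers.
\end{proof}

\section{Solvable Groups and Linear Models} \label{section:groups}

Propositions~\ref{prop:cyclic}, \ref{prop:lines}, and \ref{prop:unit} together say that the fixed components of a symplectomorphism of prime order of a quantum projective space are quantum projective spaces, with distinct eigenvalues on $L$. We will also use repeatedly that a periodic symplectomorphism $g$ of a quantum projective space $F$ acts trivially on cohomology, so that
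\begin{equation} \label{euler}
\chi(F^g)=\chi(F).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use induction on $|\Gamma|$. If $\Gamma$ is nontrivial, let $H$ be a normal subgroup of prime index $p$, and let $g \in \wt\Gamma$ map to a generator of $\Gamma/H$. Then $M^\Gamma$ is the union of the loci $F^g$, where $F$ runs over the $g$-invariant components of $M^H$. Each such $F$ is a quantum projective space on which $g$ acts trivially or with order $p$. With Lemma~\ref{lem:recognition}, this proves (a).

If two components of $M^\Gamma$ lie in different components of $M^H$, their characters differ on $\wt H$. If they lie in the same one, their characters differ on $g$. This proves (b).

By (\ref{euler}), $\chi(M^\Gamma)$ is the sum of $\chi(F)$ over the invariant components $F$, so it is at most $\chi(M^H)$. If $\wt\Gamma$ is abelian, then $F$ and $gF$ have the same character, so every component of $M^H$ is invariant and $\chi(M^\Gamma)=\chi(M^H)$. This proves (c).
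\end{proof}

For Theorem~\ref{thm:linear} we use induction on $n$, allowing actions which are not faithful. All the data of such an action are pulled back from the quotient that acts faithfully, and a trivial action is modeled by $n+1$ copies of one character. So in the inductive step we may assume that $\Gamma$ is nontrivial and acts faithfully.

Let $A \subset \Gamma$ be a nontrivial cyclic normal subgroup. The components $F_\lambda=M^A_\lambda$ of $M^A$ are quantum projective spaces of smaller dimension, and $\sum\chi(F_\lambda)=n+1$. The group $\wt\Gamma$ permutes them as it permutes the characters $\lambda$ of $\wt A$. Let $\wt\Gamma_\lambda$ be the stabilizer of $\lambda$; it acts on $L|_{F_\lambda}$.

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
(a) Take $A$ central, and let $z \in \wt\Gamma$ lift a generator. We claim that
\begin{equation} \label{induced}
\theta_M(g)=\sum_{\lambda\,:\,g\lambda=\lambda}\theta_{F_\lambda}(g) \qquad \text{for all } g \in \wt\Gamma.
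\end{equation}
We have $zgz^{-1}=\zeta g$ for a scalar $\zeta$. If $\zeta \neq 1$, then $g$ fixes no $\lambda$. Also $\theta_M(g)=\theta_M(zgz^{-1})=\zeta\theta_M(g)$, so both sides vanish. If $\zeta=1$, then $g$ preserves each $F_\lambda$, and by Theorem~\ref{thm:main}(b), $z$ preserves each component of $M^g$. Applying (\ref{euler}) to the action of $z$ on these components, we see that both sides equal the sum of $\chi(F)\lambda_F(g)$ over the components $F$ of $M^g \cap M^z$.

By induction, $\theta_{F_\lambda}$ is the character of a representation $V_\lambda$ of $\wt\Gamma_\lambda$, on which $\wt A$ acts by $\lambda$. Equation (\ref{induced}) says that $\theta_M$ is the character of the sum $V$ of the representations induced from the $V_\lambda$, one for each orbit. The $\lambda$-eigenspace of $\wt A$ in $V$ is $V_\lambda$.

The formation of $\theta_M$ commutes with restriction to subgroups, so in comparing fixed loci we may assume $H=\Gamma$. Let $\mu$ be a weight one character of $\wt\Gamma$, and let $\lambda$ be its restriction to $\wt A$. If $F_\lambda$ is empty, then so are $M^\Gamma_\mu$ and $(\PP V)^\Gamma_\mu$. Otherwise $F_\lambda$ is $\Gamma$-invariant, and
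$$M^\Gamma_\mu=(F_\lambda)^\Gamma_\mu, \qquad (\PP V)^\Gamma_\mu=(\PP V_\lambda)^\Gamma_\mu,$$
so the claim follows by induction. The ages agree because formula (\ref{age}) applies to both $M$ and $\PP V$.

\medskip
(b) The group $\wt\Gamma$ is generated by $U(1)$ and a finite subgroup, and $\theta_M$ has weight one. By (a), its restriction to every nilpotent subgroup of this finite group is a character. The claim follows from Brauer's characterization of virtual characters.

\medskip
(c) We show that $\wt\Gamma$ has a weight one unitary representation $W$ of dimension $n+1$ with the same kernel as its action on $L$. For a faithful action this embeds $\Gamma$ in $PU(W)$.

A nontrivial supersolvable group has a nontrivial cyclic normal subgroup $A$, and subgroups and quotients of supersolvable groups are supersolvable. By induction there are such representations $W_\lambda$ for the actions of $\wt\Gamma_\lambda$ on $L|_{F_\lambda}$. Let $W$ be the sum of the representations induced from the $W_\lambda$, one for each orbit. Its dimension is $\sum\chi(F_\lambda)=n+1$.

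Let $K \subset \wt\Gamma$ be the kernel of $W$. It preserves each $F_\lambda$ and acts trivially on each $L|_{F_\lambda}$. By Theorem~\ref{thm:main}(b), all of $M^A$ therefore lies in a single component $F$ of $M^K$, the one over which $K$ acts trivially on $L$. Since $K$ is normal, $F$ is $A$-invariant, and (\ref{euler}) gives
$$\chi(F)=\chi(F^A)=\chi(M^A)=n+1.$$
By Theorem~\ref{thm:main}(a), $F$ has dimension $2n$. So $F=M$ and $K$ acts trivially on $L$.
\end{proof}

\end{document}
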